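\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newcommand\bE{\mathbb{E}}
\newcommand\bP{\mathbb{P}}
\newcommand\bC{\mathbb{C}}
\newcommand\bR{\mathbb{R}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\cG{\mathcal{G}}
\newcommand\cE{\mathcal{E}}
\newcommand\cS{\mathcal{S}}
\newcommand\ve{\varepsilon}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\Var{Var}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\im{Im}
\DeclareMathOperator\re{Re}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Localization length and mobility edge of random band matrices]{The localization length and the mobility edge of one-dimensional random band matrices}
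\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study real ($\beta=1$) and complex ($\beta=2$) Gaussian band matrices with blocks of size $W$ and limiting spectrum $[-2,2]$. We prove that the localization length at energy $E$ is asymptotic to $\beta s(4-E^2)W^2$, where $s$ is the share of the variance of a row carried by each neighboring block. The formula holds uniformly for $2-|E|\ge W^{-4/5+\ve}$, and all eigenvectors in this range decay at least at the corresponding rate. In particular, for $N\times N$ matrices with $W=N^\alpha$ and $1/2<\alpha<5/6$, the eigenvectors with $W^{-4/5+\ve}\le2-|\lambda|\le N^{1-\ve}/W^2$ are localized. For $\beta=2$, Yang and Yin proved delocalization when $2-|\lambda|\ge N^{1+\ve}/W^2$, so the transition takes place at the mobility edge that they predicted. The proof rests on two results for the matrix Riccati transform. The first confines it to a well that becomes shallow as $|E|\uparrow2$. The second shows that the flux of a solution is then close to a geometric Brownian motion.

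\noindent{\it Keywords:} random band matrix, localization length, mobility edge, Riccati transform

\noindent{\it MSC 2020:} Primary 60B20, 82B44; secondary 60H25.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{The problem}

Fix $s\in(0,1/2)$ and $\beta\in\{1,2\}$, and put $s_0:=1-2s$. Our object is the block tridiagonal operator
\begin{equation}\label{eq:H}
(H\psi)_j=T_{j-1}^*\psi_{j-1}+V_j\psi_j+T_j\psi_{j+1}\,,\qquad \psi_j\in\bC^W\,.
\end{equation}
The $W\times W$ matrices $V_j,T_j$ are independent, centered and Gaussian. They are real if $\beta=1$ and complex if $\beta=2$. The entries of $T_j$ are i.i.d.\ with variance $s/W$, circularly symmetric in the complex case, and $V_j$ is a GOE or GUE matrix whose off-diagonal entries have variance $s_0/W$. Taking $j\in\bZ/n\bZ$ gives a band matrix $H^{(n)}$ of size $N=nW$, also known as the Wegner orbital model. As $W\to\infty$, its spectrum follows the semicircle law on $[-2,2]$.

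For an interval $I$ of blocks, let $H_I$ be the restriction of $H$ to $I$, and let $G_I(j,k)$ be the $(j,k)$ block of $(H_I-E)^{-1}$. The decay rate per block at energy $E$ is
\begin{equation}\label{eq:rate}
\gamma_W(E):=-\lim_{n\to\infty}\frac1n\,\bE\log\|\Gamma_n\|\,,\qquad \Gamma_n:=G_{[1,n]}(n,1)\,,
\end{equation}
and the localization length is $W/\gamma_W(E)$. Simulations \cite{CMI90} and the supersymmetric analysis of Fyodorov and Mirlin \cite{FM91}, together with the theory of thick wires \cite{Dor82,EL83,MPK88}, predict that this length is proportional to $\beta(4-E^2)W^2$.

The power $W^2$ is now rigorous. Schenker bounded the localization length by $W^8$ \cite{Sch09}. The exponent was lowered to $7$ in \cite{PSSS19} and to $4$ in \cite{CS22,CPSS24}, and Drogin reached $W^2$ for a broad class of band matrices \cite{Dro25}. Fan and Zou proved Poisson statistics in the bulk for $W^2\ll N/\log N$ \cite{FZ26}. In the other direction, bulk eigenvectors are delocalized when $W\ge N^{1/2+\ve}$ \cite{YauYin25,ER25}. At the endpoints $\pm2$, the eigenvalue statistics change at the larger bandwidth $W=N^{5/6}$ \cite{Sod10,LZ24}.

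The factor $4-E^2$ becomes decisive between these two thresholds. For $N^{1/2}\ll W\ll N^{5/6}$, the predicted length crosses $N$ when $2-|E|$ is of order $N/W^2$. A single matrix should then have both localized and delocalized eigenvectors, separated by a mobility edge. Yang and Yin made this prediction precise for \eqref{eq:H} with $\beta=2$, and proved delocalization on the inner side of the conjectured edge \cite{YangYin25}. They left localization on the outer side as an open problem. A bound of order $W^2$ says nothing about it, since $W^2\gg N$. To our knowledge, the literature contains neither an upper bound with the factor $4-E^2$ nor a proof of the predicted constant in the bulk. We obtain both.

\subsection{Main results}

Set
\begin{equation}\label{eq:gamma}
\gamma(E):=\frac1{\beta sW(4-E^2)}\,,\qquad
\cE_\ve:=\bigl\{E\in\bR\,:\,2-|E|\ge W^{-4/5+\ve}\bigr\}\,.
\end{equation}
An event holds \emph{with overwhelming probability} if, for every $D>0$, its probability is at least $1-W^{-D}$ for all large $W$.

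\begin{theorem}[Localization length]\label{thm:length}
Fix $\ve,\delta>0$. For all large $W$ and all $E\in\cE_\ve$, the limit \eqref{eq:rate} exists and
\begin{equation*}
\Bigl|\frac{\gamma_W(E)}{\gamma(E)}-1\Bigr|\le W^\delta\bigl(W(2-|E|)^{5/4}\bigr)^{-1/2}\,.
\end{equation*}
In particular, $\gamma_W/\gamma\to1$ uniformly on $\cE_\ve$.
\end{theorem}

\begin{theorem}[Decay of eigenvectors]\label{thm:vectors}
Fix $\ve\in(0,1)$ and $K>0$, and let $3\le n\le W^K$. With overwhelming probability, every normalized eigenvector $\psi$ of $H^{(n)}$ with eigenvalue $\lambda\in\cE_\ve$ has a center $j_0\in\bZ/n\bZ$ such that
\begin{equation}\label{eq:decay}
|\psi_j|\le\exp\bigl(W^\ve-(1-\ve)\,\gamma(\lambda)\dist(j,j_0)\bigr)\,,\qquad j\in\bZ/n\bZ\,.
\end{equation}
\end{theorem}

\begin{theorem}[Mobility edge]\label{thm:edge}
Let $\beta=2$, let $n$ and $W$ be odd, and suppose that $W=N^{\alpha+o(1)}$ for a fixed $\alpha\in(1/2,5/6)$. Fix $\ve\in(0,1/6)$ and $\delta>0$. With overwhelming probability, the following hold for every normalized eigenvector $\psi$ of $H^{(n)}$, with eigenvalue $\lambda$.
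\begin{enumerate}
\item[\textup{(i)}] If $2-|\lambda|\ge N^{1+\ve}/W^2$, then $\|\psi\|_\infty^2\le N^{-1+\delta}$.
\item[\textup{(ii)}] If $W^{-4/5+\ve}\le2-|\lambda|\le N^{1-\ve}/W^2$, then all but $\exp(-N^{\ve/3})$ of the mass of $\psi$ lies on at most $3N^{1-\ve/2}$ cyclically consecutive coordinates.
\end{enumerate}
\end{theorem}

Part (i) is the delocalization theorem of \cite{YangYin25}. We quote it for comparison and do not use it. Part (ii) is new, and it also holds for $\beta=1$ and without the parity condition. Its range of energies is nonempty for every $\alpha<5/6$ once $\ve$ is small.

\begin{remark}\label{rem:window}
We prove nothing about energies with $2-|E|<W^{-4/5+\ve}$. Localization is conjectured in \cite{YangYin25} for these energies too, and that part of the conjecture is not settled here. For small $\ve$, this window is narrower than $N/W^2$ by a power of $N$, so it does not affect the location of the transition. The exponent $4/5$ is the natural limit of the method. It marks the edge scale of \cite{Sod10}, at which our small parameter $(W(2-|E|)^{5/4})^{-1}$ becomes of order one.
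\end{remark}

The strategy has a parallel in the work of Kim, Kim and Yi on the one-dimensional Anderson Hamiltonian \cite{KKY26}. Following \cite{McK94}, they pass to the Riccati diffusion $dX=(a-X^2)\,dt+dB$, which stays for a long time in a well at $\sqrt a$. Since the level $a$ and the length of the interval vary together, they keep the dependence on $a$ in every estimate. They then obtain exact constants by combining this with the concentration of the profile of the eigenfunction.

For \eqref{eq:H}, the Riccati transform is a Markov chain of $W\times W$ matrices $A_j$. We observe it through the Stieltjes transform of $A_j$ near one complex point. The slope of that function follows a discrete form of the same Riccati equation, with a complex level $a$ that tends to zero at the spectral edge. Theorem~\ref{thm:well} shows that the chain remains in the well. Only three complex numbers need to be tracked, because the positivity identity \eqref{eq:fourth} controls all higher derivatives. Theorem~\ref{thm:flux} shows that the spectral profile of a solution then concentrates. This makes its flux a martingale up to a negligible drift, with relative variance $4\gamma(E)$ per block. The logarithm of the flux therefore decreases at rate $2\gamma(E)$.

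We use no theorem of \cite{KKY26}. Several ideas are borrowed from earlier work. That multiplicative fluctuations force decay is the principle of \cite{Sch09}. Growing a wire slice by slice in front of an ideal lead is the scheme of \cite{Dor82,MPK88}. The approximate martingale is a spatial analogue of the resolvent along characteristics \cite{vSW19,YauYin25}. A single step is analyzed by Gaussian integration by parts and the Poincar\'e inequality, as in \cite{PS11}. The passage from a fixed energy to eigenvectors adapts \cite{vDK89,ETV11,Chu14}.

Section~\ref{sec:Riccati} contains the two results on the Riccati transform. Section~\ref{sec:Green} transfers them to the Green's function. Sections~\ref{sec:length} and~\ref{sec:vectors} deduce the main theorems, and three auxiliary lemmas are proved in Appendix~\ref{apx}.

\medskip
\noindent\textbf{Notation.}
The constants $c,C>0$ depend only on $s$, and $C_p$ also depends on $p$. We take $W$ large in terms of all fixed parameters. We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, $\|\cdot\|_{(q)}$ for the Schatten norm, and $\|\cdot\|_p$ for the $L^p(\bP)$ norm, where $p\ge2$ is fixed. Inner products are linear in the second argument. When $\beta=1$, self-adjoint means real symmetric. We write $Z\prec B$, or $Z=O_\prec(B)$, if for every $\delta>0$ we have $|Z|\le W^\delta B$ with overwhelming probability. Such bounds are uniform in the deterministic energy $E\in\cE_\ve$ and in all indices up to $W^K$.

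\section{The Riccati transform of a band matrix}\label{sec:Riccati}

In this section and the next, $\ve$ and $K$ are fixed, $E\in\cE_\ve$, and $\gamma=\gamma(E)$. Put
\begin{equation*}
\rho:=\sqrt{1-E^2/4}\,,\qquad m:=-\frac E2+i\rho\,,\qquad g:=W\rho^{5/2}\,,\qquad \sigma:=\frac1{\rho\sqrt W}\,.
\end{equation*}
Then
\begin{equation}\label{eq:scales}
|m|=1\,,\qquad -\frac1m=E+m\,,\qquad g\ge W^\ve\,,\qquad \sigma^2=\frac{\sqrt\rho}g=4\beta s\gamma\,.
\end{equation}
Let $D_r:=\{\zeta:|\zeta-m|\le r\rho\}$. We often use that
\begin{equation}\label{eq:Harnack}
\tfrac12|x-sm|\le|x-s\zeta|\le\tfrac32|x-sm|\,,\qquad x\in\bR\,,\ \zeta\in D_{1/2}\,.
\end{equation}

\subsection{The Riccati recursion and its well}

Starting from an invertible self-adjoint $A_0$ and a vector $v_0\ne0$, which is real if $\beta=1$, define
\begin{equation}\label{eq:Riccati}
A_{j+1}:=V_{j+1}-E-T_j^*A_j^{-1}T_j\,,\qquad v_{j+1}:=-T_j^*A_j^{-1}v_j\,.
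\end{equation}
This is Gaussian elimination for $H-E$ with a source $v_0$ in block $0$. Almost surely, all $A_j$ are invertible and all $v_j$ are nonzero. To a pair $(A,v)$ we attach two functions on the upper half-plane $\bC_+$,
\begin{equation*}
f(\zeta):=\frac1W\tr(A-s\zeta)^{-1}\,,\qquad h(\zeta):=\langle v,(A-s\zeta)^{-1}v\rangle\,.
\end{equation*}

We first describe their evolution heuristically. For large $W$, one step of \eqref{eq:Riccati} replaces $f$ by the inverse function of $\phi-f$, where
\begin{equation*}
\phi(\zeta):=-\frac1s\Bigl(\frac1\zeta+E+s_0\zeta\Bigr)\,,\qquad \phi(m)=2m\,,\qquad \phi'(m)=2+a\,,\qquad a:=\frac{i\rho E-2\rho^2}s\,.
\end{equation*}
Hence the property $f(m)=m$ persists, and the slope $y=f'(m)$ evolves by $y\mapsto1/(2+a-y)$. For small $\rho$, the increment of $1-y$ is approximately $a-(1-y)^2$. This is the drift of the diffusion in \cite{KKY26}. The relaxation time in its well is of order $\rho^{-1/2}$, and the fluctuations will be smaller than the width of the well by a factor $g$.

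We now give the precise definitions. The number $a$ is real only for $E=0$, where it is less than $-4$. Thus $\mu+\mu^{-1}=2+a$ has a unique root with $|\mu|<1$. As $\rho\to0$ we have $\mu=1-\sqrt a+O(\rho)$, with $|a|=2\rho/s$ and $|\arg a|\to\pi/2$. Together with continuity in $E$, this gives
\begin{equation}\label{eq:mu}
c\le|\mu|\le1-c\sqrt\rho\,,\qquad|1-\mu|\le C\sqrt\rho\,.
\end{equation}
Set $m_0:=m$ and $m_1:=\mu$, and define $m_2$ by $m_2=\mu^3(m_2-\phi''(m))$. By \eqref{eq:mu}, $|m_2|\le C\rho^{-1/2}$. The position of $A$ in the well is measured by
\begin{equation*}
\xi_k(A):=\rho^{k-3/2}\bigl(f^{(k)}(m)-m_k\bigr)\,,\quad k=0,1,2\,,\qquad|\xi|:=\max_k|\xi_k|\,.
\end{equation*}
We call an invertible self-adjoint matrix $A$ \emph{regular} if $|\xi(A)|\le g^{-1/2}$. Lemma~\ref{lem:start} provides a matrix with $|\xi|\le C/g$.

\begin{lemma}\label{lem:regular}
Every self-adjoint $A$ satisfies
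\begin{equation}\label{eq:S4}
\|(A-s\zeta)^{-1}\|_{(4)}^4\le CW\rho^{-3/2}\bigl(1+|\xi(A)|\bigr)\,,\qquad\zeta\in D_{1/2}\,.
\end{equation}
Moreover, there are $c_0>0$ and $r\in(0,1/20)$, depending only on $s$, such that the following hold for regular $A$ and $\Phi:=\phi-f$.
\begin{enumerate}
\item[\textup{(i)}] At most $W/2$ eigenvalues of $A$ lie in $[-c_0,c_0]$.
\item[\textup{(ii)}] On $D_{1/2}$, $|f''|\le C\rho^{-1/2}$ and $|f'''|\le C\rho^{-3/2}$.
\item[\textup{(iii)}] For $\zeta\in D_{4r}$, the equation $\Phi(\omega)=\zeta$ has exactly one solution $\Psi(\zeta)$ in $\bC_+$. The function $\Psi$ is analytic, takes values in $D_{1/2}$, and satisfies $|\Psi'|\le2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x_i$ be the eigenvalues of $A$ and $z_i:=(x_i-sm)^{-1}$. Since $\im z_i=s\rho|z_i|^2$ and $2(\im z_i)^2=|z_i|^2-\re z_i^2$,
\begin{equation}\label{eq:fourth}
\frac1W\sum_i|z_i|^2=\frac{\im f(m)}{s\rho}\,,\qquad
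\frac1W\sum_i|z_i|^4=\frac1{2s^3\rho^2}\Bigl(\frac{\im f(m)}\rho-\re f'(m)\Bigr)\,.
\end{equation}
The last bracket equals $1-\re\mu+\sqrt\rho\,(\im\xi_0-\re\xi_1)$. So \eqref{eq:S4} follows from \eqref{eq:mu} and \eqref{eq:Harnack}.

Let $A$ be regular. By the first identity in \eqref{eq:fourth}, the fraction of eigenvalues in $[-c_0,c_0]$ is at most $(1+g^{-1/2})(s+c_0)^2/s$. As $s<1/2$, this gives (i). The bound on $f'''$ follows from \eqref{eq:S4}, and integrating it from $m$ gives the bound on $f''$.

For (iii), note that
\begin{equation}\label{eq:Phi}
\Phi(m)=m-\rho^{3/2}\xi_0\,,\qquad\Phi'(m)=\mu^{-1}-\sqrt\rho\,\xi_1\,.
\end{equation}
By (ii), we can choose $r$ so that $|\Phi'-\mu^{-1}|\le1/2$ on $D_{10r}$. Then $|\Phi(\omega)-\Phi(\tilde\omega)|\ge|\omega-\tilde\omega|/2$ on this disc, and its image contains $D_{4r}$. This defines $\Psi$. It remains to prove uniqueness in $\bC_+$. For $\omega\in\bC_+$, the inequality $\im\Phi(\omega)>0$ reads
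\begin{equation*}
s_0+\frac{s^2}W\sum_i\frac1{|x_i-s\omega|^2}<\frac1{|\omega|^2}\,.
\end{equation*}
Two distinct solutions $\omega,\tilde\omega$ would satisfy
\begin{equation*}
s_0+\frac{s^2}W\sum_i\frac1{(x_i-s\omega)(x_i-s\tilde\omega)}=\frac1{\omega\tilde\omega}\,,
\end{equation*}
which contradicts the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Confinement to the well}

\begin{theorem}\label{thm:well}
Let $A_0$ be deterministic with $|\xi(A_0)|\le C/g$, and let $n\le W^K$. Then
\begin{equation*}
\max_{j\le n}|\xi(A_j)|\prec g^{-1}\,.
\end{equation*}
\end{theorem}

The proof iterates an estimate for a single step. Fix a deterministic regular $A$, write $\xi_k=\xi_k(A)$, and let $(T,V)$ have the law of $(T_0,V_1)$. Put $A_+:=V-E-T^*A^{-1}T$.

\begin{proposition}\label{prop:stepA}
For $k=0,1,2$,
\begin{align}
\bE\,\xi_k(A_+)&=\mu^{k+1}\xi_k+O\Bigl(\sqrt\rho\,\Bigl(g^{-1}+\sum_{l<k}|\xi_l|\Bigr)\Bigr)\,,\label{eq:meanxi}\\
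\|\xi_k(A_+)-\bE\,\xi_k(A_+)\|_p&\le C_p\,\rho^{1/4}g^{-1}\,.\label{eq:noisexi}
\end{align}
\end{proposition}

We start with some preparations, which also serve the next subsection. For $\zeta\in D_{3r}$, let
\begin{equation*}
\cG=\cG(\zeta):=\begin{pmatrix}A&T\\T^*&V-E-s\zeta\end{pmatrix}^{-1},\qquad
f_-:=\frac1W\tr\cG_{11}\,,\qquad f_+:=\frac1W\tr\cG_{22}\,.
\end{equation*}
Since $\cG_{22}=(A_+-s\zeta)^{-1}$, the function $f_+$ is the one attached to $A_+$. Set
\begin{equation*}
\omega(\zeta):=\bE f_+(\zeta)\,,\qquad R(\zeta):=(A-s\omega(\zeta))^{-1}\,.
\end{equation*}
Let $P$ be the projection onto the second block, so that $\cG'=s\cG P\cG$.

Let $\Lambda$ be the random variable of Lemma~\ref{lem:Gauss}\,(ii), which applies by Lemma~\ref{lem:regular}\,(i). If $\psi=\cG b$, then $A\psi_1=b_1-T\psi_2$ and $T^*\psi_1=b_2-(V-E-s\zeta)\psi_2$. Therefore
\begin{equation}\label{eq:control}
|\cG b|\le C\Lambda^2\bigl(|P\cG b|+|b|\bigr)\,,
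\end{equation}
and the same holds for $\cG^*$. Applying these two bounds in turn to singular values, we get
\begin{equation}\label{eq:Schatten}
\|\cG\|_{(q)}\le C\Lambda^4\bigl(\|\cG_{22}\|_{(q)}+W^{1/q}\bigr)\,,\qquad 2\le q\le\infty\,.
\end{equation}
In particular, $\|\cG\|\le C\Lambda^4/\rho$. The event $\{\Lambda>C\}$ thus contributes at most $C_pe^{-cW}$ to each $p$-th moment below. We absorb this error and treat $\Lambda$ as a constant.

For a deterministic matrix $Q$, the Gaussian Poincar\'e inequality in $L^p$ gives
\begin{equation}\label{eq:Poincare}
\|\tr Q\cG-\bE\tr Q\cG\|_p\le C_pW^{-1/2}\,\bigl\|\,\|\cG Q\cG\|_{(2)}\bigr\|_p\,.
\end{equation}
Finally, put $\iota:=2/\beta-1\in\{0,1\}$. Integrating by parts in the identities $A\cG_{11}+T\cG_{21}=1$ and $T^*\cG_{12}+(V-E-s\zeta)\cG_{22}=1$ yields
\begin{align}
\bE\,\cG_{11}-R&=sR\,\bE[(f_+-\omega)\cG_{11}]+\frac\iota WR\,\bE\,\cG_{11}'\,,\label{eq:Stein1}\\
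-1&=\bE[(E+s\zeta+sf_-+s_0f_+)f_+]+\frac\iota W\,\bE\Bigl[f_-'+\frac{s_0}sf_+'\Bigr]\,.\label{eq:Stein2}
\end{align}

\begin{proof}[Proof of Proposition~\ref{prop:stepA}]
We first show that $\omega$ is close to $\Psi$. By Lemma~\ref{lem:regular}\,(i), on $\{\Lambda\le C\}$ the matrix $A_+$ is the sum of a matrix of norm at most $C$ and a matrix of rank at most $W/2$. Hence $\|\cG_{22}\|_{(2)}^2\ge cW$ on this event. Since $W\im f_+=s\im\zeta\,\|\cG_{22}\|_{(2)}^2$, we deduce from this and \eqref{eq:Schatten} that
\begin{equation*}
\im\omega\ge c\rho\,,\qquad\bE\|\cG'\|_{(1)}\le\bE\|\cG\|_{(2)}^2\le CW\rho^{-1}\im\omega\,.
\end{equation*}
Then \eqref{eq:Poincare} and the bound on $\|\cG\|$ give
\begin{equation*}
\Var(W^{-1}\tr Q\cG)\le C\|Q\|^2W^{-2}\rho^{-3}\im\omega\,.
\end{equation*}
Take the normalized trace of \eqref{eq:Stein1}, insert it into \eqref{eq:Stein2}, and divide by $\omega$. Both $s\|R\|$ and $1/|\omega|$ are at most $1/\im\omega$, so
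\begin{equation}\label{eq:selfcons}
|\Phi(\omega)-\zeta|\le\frac C{W^2\rho^3}+C\iota\Bigl(\frac{|\bE\tr R\cG_{11}'|}{W^2}+\frac{\im\omega}{W\rho|\omega|}\Bigr)\,.
\end{equation}
The right-hand side is at most $C/(W\rho)=C\rho^{3/2}/g$. By Lemma~\ref{lem:regular}\,(iii), $\omega=\Psi(\Phi(\omega))$ lies in $D_{1/2}$. In particular, $|\omega'|\le C$ on $D_{2r}$ by Cauchy's estimate.

When $\iota=1$, we need a better bound on the last two terms of \eqref{eq:selfcons}. The second is now $O(1/W)$. For the first, \eqref{eq:Stein1} gives $|\tr Q(\bE\cG_{11}-R)|\le C\|Q\|/\rho$ on $D_{3r}$ for every fixed $Q$. We differentiate this at $\zeta\in D_{2r}$ using Cauchy's estimate, and then choose $Q=R(\zeta)$. This gives
\begin{equation*}
\frac1W\,\bE\tr R\cG_{11}'=\frac{\omega'f''(\omega)}{2s}+O\Bigl(\frac1{W\rho^3}\Bigr)=O(\rho^{-1/2})\,.
\end{equation*}
For both values of $\beta$, we conclude that $|\omega-\Psi|\le C\rho^2/g$ on $D_{2r}$. Hence
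\begin{equation}\label{eq:omegaPsi}
\rho^{k-3/2}\,\bigl|\omega^{(k)}(m)-\Psi^{(k)}(m)\bigr|\le C\sqrt\rho\,g^{-1}\,,\qquad k=0,1,2\,.
\end{equation}

We next compute the derivatives of $\Psi$. Let $\zeta_0:=\Psi(m)$. By \eqref{eq:Phi}, $\Phi(\zeta_0)-\Phi(m)=\rho^{3/2}\xi_0$, and so $|\zeta_0-m|\le2\rho^{3/2}|\xi_0|$. By Lemma~\ref{lem:regular}\,(ii), between $m$ and $\zeta_0$ we have
\begin{equation*}
\Phi'=\mu^{-1}-\sqrt\rho\,\xi_1+O(\rho|\xi_0|)\,,\qquad
-\Phi''=m_2-\phi''(m)+\rho^{-1/2}\xi_2+O(|\xi_0|)\,.
\end{equation*}
Since $\Psi'(m)=1/\Phi'(\zeta_0)$ and $\Psi''(m)=-\Phi''(\zeta_0)\Psi'(m)^3$, it follows that
\begin{align*}
\rho^{-3/2}(\Psi(m)-m)&=\mu\xi_0+O(\sqrt\rho\,|\xi|^2)\,,\\
\rho^{-1/2}(\Psi'(m)-\mu)&=\mu^2\xi_1+O\bigl(\sqrt\rho\,(|\xi_0|+|\xi|^2)\bigr)\,,\\
\rho^{1/2}(\Psi''(m)-m_2)&=\mu^3\xi_2+O\bigl(\sqrt\rho\,(|\xi_0|+|\xi_1|+|\xi|^2)\bigr)\,.
\end{align*}
As $|\xi|^2\le1/g$, these expansions and \eqref{eq:omegaPsi} prove \eqref{eq:meanxi}.

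We turn to the fluctuations. Let $\Xi:=\|\,|\xi(A_+)|\,\|_p$, which is finite because $f_+$ is bounded on $D_{3r}$. We have $\|\cG P\cG\|_{(2)}\le\|\cG\|_{(4)}^2$. Combining \eqref{eq:Poincare}, \eqref{eq:Schatten}, and \eqref{eq:S4} for $A_+$, we obtain
\begin{equation}\label{eq:noisef}
\|f_+(\zeta)-\omega(\zeta)\|_p\le C_pW^{-1}\rho^{-3/4}(1+\Xi)^{1/2}\,,\qquad\zeta\in D_{3r}\,.
\end{equation}
By Cauchy's formula, the left-hand side of \eqref{eq:noisexi} is at most $C_p\rho^{1/4}g^{-1}(1+\Xi)^{1/2}$. Together with \eqref{eq:meanxi}, this forces $\Xi\le1$, and \eqref{eq:noisexi} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:well}]
If $\Delta_i$ are martingale differences with $\|\Delta_i\|_p\le b$, then Burkholder's inequality and \eqref{eq:mu} give, for $k\ge1$,
\begin{equation}\label{eq:Burkholder}
\Bigl\|\sum_{i\le j}\mu^{k(j-i)}\Delta_i\Bigr\|_p\le C_p\,\rho^{-1/4}b\,,\qquad\sum_{i\ge0}|\mu|^{ki}\le C\rho^{-1/2}\,.
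\end{equation}
Let $\tau$ be the first index at which $A_j$ is not regular. We apply \eqref{eq:Burkholder} to the variables $\xi_k(A_i)$, centered conditionally on the past and multiplied by $\mathbf 1_{\{i\le\tau\}}$. Iterating Proposition~\ref{prop:stepA} and taking a union bound over $j$, we find
\begin{equation*}
\max_{j\le\tau\wedge n}|\xi_k(A_j)|\le O_\prec(g^{-1})+C\sum_{l<k}\max_{j\le\tau\wedge n}|\xi_l(A_j)|\,.
\end{equation*}
Taking $k=0,1,2$ in turn gives $\max_{j\le\tau\wedge n}|\xi(A_j)|\prec g^{-1}$. On $\{\tau\le n\}$, this maximum exceeds $g^{-1/2}$. Since $g\ge W^\ve$, we have $\tau>n$ with overwhelming probability.
\end{proof}

\subsection{Concentration of the profile and decay of the flux}

For a pair $(A,v)$, write $[v]:=|(A-sm)^{-1}v|$, and define
\begin{equation*}
F:=\im h(m)=s\rho[v]^2\,,\qquad X_k:=\frac{\rho^kh^{(k)}(m)}F\,,\quad k=1,2\,,\qquad|X|:=|X_1|+|X_2|\le3\,.
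\end{equation*}
The quantity $F$ is the flux absorbed by a lead with self-energy $sm$. The numbers $X_k$ describe the spectral measure of the unit vector $(A-sm)^{-1}v/[v]$ with respect to $A$. They are linear combinations of the first two Fourier coefficients of its image under $x\mapsto(x-s\bar m)/(x-sm)$. Let $F_j$ and $X(j)$ be the values at $(A_j,v_j)$.

\begin{theorem}\label{thm:flux}
In the setting of Theorem~\ref{thm:well}, let $v_0$ be deterministic. Then
\begin{align}
|X(j)|&\prec|\mu|^j+g^{-1/2}\,,\qquad j\le n\,,\label{eq:profile}\\
\log\frac{F_n}{F_0}&=-2\gamma n+O_\prec\bigl(g^{-1}+\sqrt{\gamma n}+\gamma n\,g^{-1/2}\bigr)\,.\label{eq:flux}
\end{align}
\end{theorem}

The concentration \eqref{eq:profile} is essential for \eqref{eq:flux}. Without it, our bound on the drift of $F$ would be as large as the variance term that causes the decay.

We return to a single step from a regular $A$, and identify a vector $v$ with $(v,0)\in\bC^{2W}$. Put $v_+:=-T^*A^{-1}v$ and
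\begin{equation*}
h_+(\zeta):=\langle v,\cG_{11}v\rangle=\langle v,A^{-1}v\rangle+\langle v_+,(A_+-s\zeta)^{-1}v_+\rangle\,.
\end{equation*}
Up to a real constant, $h_+$ is the function attached to $(A_+,v_+)$. Since $P\cG v=(A_+-s\zeta)^{-1}v_+$,
\begin{equation}\label{eq:Ward}
|P\cG v|^2=|P\cG^*v|^2=\frac{\im h_+(\zeta)}{s\im\zeta}\,.
\end{equation}
We also record from \eqref{eq:noisef} that $\|f_+-\omega\|_p\le C_p/(W\rho)$.

\begin{lemma}\label{lem:iso}
For $\zeta\in D_{3r}$ and deterministic $v,w\in\bC^W$,
\begin{equation*}
\bigl\|\,|\cG v|+|\cG^*v|\,\bigr\|_p\le C_p[v]\,,\qquad
\|\langle w,(\cG_{11}-R)v\rangle\|_p\le C_pW^{-1/2}[v][w]\,.
\end{equation*}
\end{lemma}

\begin{proof}
Assume $[v]=[w]=1$, and let $x:=(A-sm)^{-1}v$. Then $\cG v=(x,0)-\cG(smx,T^*x)$, and likewise for $\cG^*$. This shows that $|\cG v|+|\cG^*v|\le C\Lambda^5/\rho$. With \eqref{eq:control} and \eqref{eq:Ward}, it also gives
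\begin{equation}\label{eq:selfbound}
|\cG v|^2+|\cG^*v|^2\le C\Lambda^6\bigl(1+\rho^{-1}\im h_+\bigr)\,.
\end{equation}
Let $M<\infty$ be the supremum over $[v]=1$ of the $L^p$ norm of the left-hand side. By \eqref{eq:Poincare}, the centered variable $\langle w,(\cG_{11}-\bE\cG_{11})v\rangle$ has $L^p$ norm at most $C_pMW^{-1/2}$. Since $[R^*w]\le C/\rho$, the identity \eqref{eq:Stein1} gives
\begin{equation}\label{eq:bias}
|\langle w,(\bE\cG_{11}-R)v\rangle|\le C_pM\Bigl(\frac1{W^{3/2}\rho^2}+\frac\iota{W\rho}\Bigr)=C_pM\rho\,(\sigma^3+\iota\sigma^2)\,.
\end{equation}
Thus $\|\langle w,(\cG_{11}-R)v\rangle\|_p\le C_pMW^{-1/2}$. By \eqref{eq:Harnack}, $\im\langle v,Rv\rangle\le C\rho$. Inserting these bounds into \eqref{eq:selfbound} yields $M\le C_p(1+\sigma M)$. As $\sigma\to0$, we get $M\le C_p$, which proves both estimates.
\end{proof}

Define $\eta:=\im h_+(m)/F-1$ and $Y_k:=\rho^kh_+^{(k)}(m)/F$. After the step, $F$ and $X_k$ become $(1+\eta)F$ and $Y_k/(1+\eta)$. Put
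\begin{equation*}
d:=\sqrt\rho\,(|\xi|+g^{-1})\,,\qquad\text{so that}\qquad\sigma^2\le d\le2\sigma\,.
\end{equation*}

\begin{proposition}\label{prop:stepv}
Let $v\ne0$ be deterministic, and real if $\beta=1$. For $k=1,2$,
\begin{gather}
\|\eta\|_p+\|Y_k-\bE Y_k\|_p\le C_p\sigma\,,\qquad
\bE Y_k=\mu^kX_k+O\Bigl(d+\sqrt\rho\sum_{1\le l<k}|X_l|\Bigr)\,,\label{eq:stepY}\\
\bE\,\eta=O\bigl(d(|X|+\sigma)\bigr)\,,\qquad
\bE\,\eta^2=4\gamma+O\bigl(\sigma^2(|X|+\sigma)\bigr)\,.\label{eq:stepeta}
\end{gather}
\end{proposition}

\begin{proof}
Normalize $[v]=1$. Then $F=s\rho$, and $|h^{(k)}|\le C\rho^{1-k}$ on $D_{1/2}$ for $k=1,2,3$. Write $h_+=h\circ\omega+\Delta$. By Lemma~\ref{lem:iso} and \eqref{eq:bias}, on $D_{3r}$,
\begin{equation*}
\|\Delta\|_p\le C_p\rho\sigma\,,\qquad|\bE\Delta|\le C\rho\sigma^2\,.
\end{equation*}
By \eqref{eq:meanxi}, we have $|\omega(m)-m|\le C\rho d$, $|\omega'(m)-\mu|\le Cd$ and $|\omega''(m)|\le C\rho^{-1/2}$. The chain rule for $h\circ\omega$ and Cauchy's formula for $\Delta$ now give the assertions on $Y_k$.

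For the rest of the proof, all functions of $\zeta$ are evaluated at $m$. Taylor's formula gives
\begin{equation}\label{eq:eta}
\eta=\frac{\im\Delta}{s\rho}+O(d|X|+d^2)\,,
\end{equation}
with a deterministic error. This completes the proof of \eqref{eq:stepY}.

We next estimate $\bE\Delta$. Let $u:=R^*v$, so that $[u]\le C/\rho$ and $|u|^2=1+O(d)$. As in \eqref{eq:bias},
\begin{equation*}
\bE\Delta=O(\rho\sigma^3)+\frac\iota W\langle u,\bE\cG_{11}'v\rangle\,.
\end{equation*}
We apply Lemma~\ref{lem:iso} and Cauchy's formula with $u$ fixed, and obtain
\begin{equation*}
\langle u,\bE\cG_{11}'v\rangle=s\omega'\langle v,R^3v\rangle+O(\sigma/\rho)=O\bigl((|X_2|+\sigma)/\rho\bigr)\,.
\end{equation*}
Hence $|\bE\Delta|\le C\rho\sigma^2(|X|+\sigma)$, which proves the first estimate in \eqref{eq:stepeta}.

For the second moment, we use the identity
\begin{equation*}
\Delta=-\langle u,T\cG_{21}v\rangle-s\omega\langle u,\cG_{11}v\rangle\,.
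\end{equation*}
Multiply it by $Z\in\{\bar\Delta,\Delta\}$ and integrate by parts in $T$. The derivatives that fall on $\cG_{21}$, together with the second term, contribute
\begin{equation*}
s\,\bE\bigl[(f_+-\omega)\langle u,\cG_{11}v\rangle Z\bigr]+\frac\iota W\,\bE\bigl[\langle u,\cG_{11}'v\rangle Z\bigr]=O(\sigma/W)\,.
\end{equation*}
The derivatives that fall on $Z$ give the main terms in
\begin{align*}
\bE|\Delta|^2&=\frac{2s}{\beta W}\,\bE\bigl[|P\cG v|^2\langle u,\cG_{11}^*v\rangle\bigr]+O(\sigma/W)\,,\\
\bE\,\Delta^2&=\frac{2s}{\beta W}\,\bE\bigl[\langle P\cG^*v,P\cG v\rangle\langle u,\cG_{11}v\rangle\bigr]+O(\sigma/W)\,.
\end{align*}
Here, for $\beta=1$, differentiating $Z$ produces two terms, which coincide because $\cG$ is symmetric and $v$ is real. By \eqref{eq:Ward}, $|P\cG v|^2=|P\cG^*v|^2=1+\eta$. By Lemma~\ref{lem:iso}, up to errors of order $\sigma$ in $L^p$, the factor $\langle u,\cG_{11}^*v\rangle$ equals $|u|^2=1+O(d)$, and the factor $\langle u,\cG_{11}v\rangle$ equals $\langle v,R^2v\rangle=X_1+O(d)$. Consequently,
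\begin{equation*}
\bE(\im\Delta)^2=\tfrac12\bigl(\bE|\Delta|^2-\re\bE\Delta^2\bigr)=\frac s{\beta W}\bigl(1+O(|X|+\sigma)\bigr)\,.
\end{equation*}
Since $1/(\beta sW\rho^2)=4\gamma$, the second estimate in \eqref{eq:stepeta} follows from \eqref{eq:eta}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flux}]
We stop all martingales at the time $\tau$ from the proof of Theorem~\ref{thm:well}. Write $\bE_j$ for the conditional expectation given the first $j$ steps, and $\eta_j,Y_{k,j},d_j$ for the quantities of Proposition~\ref{prop:stepv} in the next step. By Theorem~\ref{thm:well}, $\tau>n$ with overwhelming probability and $d_j\prec\sigma^2$. By \eqref{eq:stepY}, $\eta_j\prec\sigma$. Expanding $Y_{k,j}/(1+\eta_j)$ gives
\begin{equation*}
X_k(j+1)=\mu^kX_k(j)+\Delta_{k,j}+O\Bigl(\sqrt\rho\sum_{1\le l<k}|X_l(j)|\Bigr)+O_\prec(\sigma^2)\,,
\end{equation*}
where $\Delta_{k,j}:=Y_{k,j}-\bE_jY_{k,j}-(\bE_jY_{k,j})(\eta_j-\bE_j\eta_j)$ is a martingale difference of size $C_p\sigma$ in $L^p$. We have $\rho^{-1/4}\sigma=g^{-1/2}$ and $\rho^{-1/2}\sigma^2=g^{-1}$. Thus \eqref{eq:Burkholder} gives \eqref{eq:profile} for $X_1$. It then gives the same bound for $X_2$, because $\sqrt\rho\sum_{i<j}|\mu|^{2(j-1-i)}|\mu|^i\le C|\mu|^j$.

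For the flux, we write
\begin{equation*}
\log\frac{F_n}{F_0}=\sum_{j<n}\Bigl(\eta_j-\frac{\eta_j^2}2\Bigr)+O_\prec(n\sigma^3)\,.
\end{equation*}
The martingale part of the sum is $O_\prec(\sigma\sqrt n)$ by Burkholder's inequality. By \eqref{eq:stepeta} and \eqref{eq:profile}, its compensator is
\begin{equation*}
-2\gamma n+O_\prec\Bigl(\sigma^2\sum_{j<n}\bigl(|\mu|^j+g^{-1/2}\bigr)\Bigr)=-2\gamma n+O_\prec\bigl(g^{-1}+n\sigma^2g^{-1/2}\bigr)\,.
\end{equation*}
Since $\sigma^2=4\beta s\gamma$ and $\sigma\le g^{-1/2}$, this proves \eqref{eq:flux}.
\end{proof}

\section{The Green's function on a finite interval}\label{sec:Green}

We now remove the auxiliary matrix $A_0$ and the lead.

\begin{proposition}\label{prop:Green}
For $E\in\cE_\ve$ and $1\le n\le W^K$,
\begin{equation*}
\log\|\Gamma_n\|=-\gamma n+O_\prec\bigl(1+\sqrt{\gamma n}+\gamma n\,g^{-1/2}\bigr)\,.
\end{equation*}
\end{proposition}

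\begin{proof}
Take $A_0$ from Lemma~\ref{lem:start}. Let $\tilde G$ be the inverse of the matrix obtained from $H_{[0,n]}-E$ by replacing its $(0,0)$ block with $A_0$. Elimination gives $\tilde G(n,0)v_0=A_n^{-1}v_n$, and the resolvent identity gives $\tilde G(n,0)=-\Gamma_nT_0^*\tilde G(0,0)$. Hence
\begin{equation}\label{eq:FGamma}
F_n=s\rho\,\bigl|L\,\Gamma_nT_0^*\tilde G(0,0)v_0\bigr|^2\,,\qquad L:=(A_n-sm)^{-1}A_n\,.
\end{equation}
We have $\|L\|\le1+1/\rho$ and $L^{-1}=1-smA_n^{-1}$, as well as
\begin{equation*}
\tilde G(0,0)=A_0^{-1}+A_0^{-1}T_0\tilde G(1,1)T_0^*A_0^{-1}\,,\qquad
\tilde G(0,0)^{-1}=A_0-T_0G_{[1,n]}(1,1)T_0^*\,.
\end{equation*}
Each of $A_n^{-1}$, $\tilde G(1,1)$ and $G_{[1,n]}(1,1)$ has the form $(V_j+\Sigma)^{-1}$, where $\Sigma$ is self-adjoint and independent of $V_j$. By Lemma~\ref{lem:Gauss}\,(i), $\log^+\|B^{\pm1}\|\prec1$ for each $B\in\{L,T_0,\tilde G(0,0)\}$.

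Let $v_0$ run over the standard basis. The maximum of $|Bv_0|$ lies between $W^{-1/2}\|B\|$ and $\|B\|$ for any matrix $B$. Therefore \eqref{eq:FGamma} gives $\max_{v_0}\log F_n=2\log\|\Gamma_n\|+O_\prec(1)$. Since $|\log F_0|\le C\log W$ for each $v_0$, the claim follows from \eqref{eq:flux}.
\end{proof}

\section{Proof of Theorem~\ref{thm:length}}\label{sec:length}

Proposition~\ref{prop:Green} concerns polynomial lengths. We pass to the limit $n\to\infty$ by showing that $u_n:=\bE\log\|\Gamma_n\|$ is almost additive.

\begin{lemma}\label{lem:additive}
For $|E|\le2$ and $n,n'\ge1$,
\begin{equation*}
\bigl\|\log\|\Gamma_n\|\bigr\|_2\le Cn\log W\,,\qquad|u_{n+n'+1}-u_n-u_{n'}|\le C\log W\,.
\end{equation*}
\end{lemma}

\begin{proof}
With $B_j:=G_{[1,j]}(j,j)$, we have $\Gamma_n=\pm B_nT_{n-1}^*B_{n-1}\cdots T_1^*B_1$ and $B_j^{-1}=V_j-E-T_{j-1}^*B_{j-1}T_{j-1}$, where $B_0:=0$. By Lemma~\ref{lem:Gauss}\,(i), $\log^+\|B^{\pm1}\|$ has $L^2$ norm at most $C\log W$ for each factor $B$. This proves the first bound.

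Let $k:=n+1$ and $l:=n+n'+1$. The Schur complement formula at block $k$ gives
\begin{equation*}
G_{[1,l]}(1,l)=\bigl(G_{[1,n]}(1,n)T_n\bigr)\,(V_k+\Sigma)^{-1}\,\bigl(T_kG_{[k+1,l]}(k+1,l)\bigr)\,,
\end{equation*}
where $\Sigma:=-E-T_n^*B_nT_n-T_kG_{[k+1,l]}(k+1,k+1)T_k^*$. The matrix $V_k$ is independent of $\Sigma$ and of the two outer factors. Submultiplicativity and Lemma~\ref{lem:Gauss}\,(i) give $u_l\le u_n+u_{n'}+C\log W$.

Conversely, the norm of the product is at least the product of the norms of the outer factors times $|\langle x,(V_k+\Sigma)^{-1}y\rangle|$, where $x$ and $y$ are top singular vectors of these factors. We apply Lemma~\ref{lem:smallball} conditionally on everything except $V_k$, and bound $\|\Sigma\|$, $\|T_n^{-1}\|$ and $\|T_k^{-1}\|$ by Lemma~\ref{lem:Gauss}\,(i). This gives $u_l\ge u_n+u_{n'}-C\log W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:length}]
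Apply Fekete's lemma to the two sequences $u_{n-1}\pm C\log W$. It shows that the limit \eqref{eq:rate} exists, and that $|u_n+(n+1)\gamma_W(E)|\le C\log W$ for all $n\ge1$. Take $n=W^3$, so that $\gamma n\ge cg$. Proposition~\ref{prop:Green}, with the $L^2$ bound of Lemma~\ref{lem:additive} on the exceptional event, gives
\begin{equation*}
|u_n+\gamma n|\le W^{\delta/2}\gamma n\,g^{-1/2}\,.
\end{equation*}
The theorem follows, since $g$ is comparable to $W(2-|E|)^{5/4}$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:vectors} and~\ref{thm:edge}}\label{sec:vectors}

We first turn Proposition~\ref{prop:Green} into a statement about all energies at once. Cover $\cE_\ve$ by at most $4W$ intervals $J\subset\cE_\ve$ of length at most $1/W$. On each of them, $\gamma$ varies by a factor $1+O(W^{-1/5})$. Fix $J$, and set
\begin{equation*}
\gamma_J:=\inf_J\gamma\,,\qquad\ell:=\lceil W^{\ve/2}/\gamma_J\rceil\,,\qquad I_j:=[j-\ell,j+\ell]\,.
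\end{equation*}
If $n\le2\ell+3$, the right-hand side of \eqref{eq:decay} exceeds one for $\lambda\in J$. We therefore assume $n>2\ell+3$. Let $\mathcal B_j\subset\bR$ consist of the eigenvalues of $H_{I_j}$ and of the energies at which
\begin{equation}\label{eq:bad}
\|G_{I_j}(j,j-\ell)\|_{(2)}^2+\|G_{I_j}(j,j+\ell)\|_{(2)}^2>\exp\bigl(-2(1-\ve/3)\gamma_J\ell\bigr)\,.
\end{equation}

\begin{lemma}\label{lem:twobox}
With overwhelming probability, $\mathcal B_j\cap\mathcal B_k\cap J=\emptyset$ whenever $I_j\cap I_k=\emptyset$.
\end{lemma}

\begin{proof}
The resolvent identity gives
\begin{equation*}
G_{I_j}(j,j+\ell)=-G_{I_j}(j,j)\,T_j\,G_{[j+1,j+\ell]}(j+1,j+\ell)\,,
\end{equation*}
and there is a similar formula for $j-\ell$. Fix $D>0$. By Proposition~\ref{prop:Green} and Lemma~\ref{lem:Gauss}\,(i), $\bP(E\in\mathcal B_j)\le W^{-D}$ for every $E\in J$. In particular, the expected Lebesgue measure of $\mathcal B_j\cap J$ is at most $W^{-D}$.

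The left-hand side of \eqref{eq:bad} is a rational function of $E$ of degree at most $2|I_j|W$. So $\mathcal B_j$ has at most $W^C$ boundary points. The normalized trace $t$ of $H_{I_j}$ is a Gaussian variable with density at most $W^C$, and it is independent of $H_{I_j}-t$. Changing $t$ translates $\mathcal B_j$. A deterministic interval $J'\subset J$ can meet $\mathcal B_j$ only if its midpoint belongs to $\mathcal B_j$ or it contains a boundary point of $\mathcal B_j$. Hence
\begin{equation*}
\bP(\mathcal B_j\cap J'\ne\emptyset)\le W^{-D}+W^C|J'|\,.
\end{equation*}
If $I_j\cap I_k=\emptyset$, the sets $\mathcal B_j$ and $\mathcal B_k$ are independent. We condition on $\mathcal B_k$ and sum over the components $J'$ of $\mathcal B_k\cap J$. This gives $\bP(\mathcal B_j\cap\mathcal B_k\cap J\ne\emptyset)\le W^{C-D}$, and a union bound finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vectors}]
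With overwhelming probability, $\max_j\|T_j\|\le C$ and the conclusion of Lemma~\ref{lem:twobox} holds for every $J$. On this event, let $\psi$ be an eigenvector with eigenvalue $\lambda\in J$. If $\lambda\notin\mathcal B_j$, the eigenvalue equation on $I_j$ gives
\begin{equation*}
\psi_j=-G_{I_j}(j,j-\ell)\,T_{j-\ell-1}^*\psi_{j-\ell-1}-G_{I_j}(j,j+\ell)\,T_{j+\ell}\,\psi_{j+\ell+1}\,,
\end{equation*}
with the resolvent taken at $\lambda$. Therefore
\begin{equation}\label{eq:contract}
|\psi_j|\le e^{-(1-\ve)\gamma(\lambda)(\ell+1)}\max\bigl\{|\psi_{j-\ell-1}|,|\psi_{j+\ell+1}|\bigr\}\,.
\end{equation}
Let $j_0$ maximize $|\psi_j|$. Then \eqref{eq:contract} fails at $j_0$, so $\lambda\in\mathcal B_{j_0}$. By Lemma~\ref{lem:twobox}, \eqref{eq:contract} holds whenever $\dist(j,j_0)>2\ell$. Starting from such a $j$, we can iterate it at least $(\dist(j,j_0)-2\ell)/(\ell+1)$ times. Since $2\gamma(\lambda)\ell\le W^\ve$ and $|\psi_k|\le1$ for all $k$, this proves \eqref{eq:decay}.
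\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:edge}]
Only (ii) needs proof. For $\lambda$ in its range,
\begin{equation*}
1/\gamma(\lambda)\le4W(2-|\lambda|)\le4nN^{-\ve}\,.
\end{equation*}
We apply Theorem~\ref{thm:vectors} with $\ve/4$ in place of $\ve$. It gives $|\psi_j|\le\exp(W^{\ve/4}-N^{\ve/2}/8)$ whenever $\dist(j,j_0)>nN^{-\ve/2}$. These blocks carry mass at most $\exp(-N^{\ve/3})$, and the remaining blocks contain at most $3N^{1-\ve/2}$ coordinates.
\end{proof}

\appendix
\section{Auxiliary estimates}\label{apx}

The first lemma collects standard facts on Gaussian matrices. Throughout, $(T,V)$ has the law of $(T_0,V_1)$.

\begin{lemma}\label{lem:Gauss}
The following hold.
\begin{enumerate}
\item[\textup{(i)}] For deterministic self-adjoint $\Sigma$ and $t>0$,
\begin{equation*}
\bP\bigl(\|(V+\Sigma)^{-1}\|>t\bigr)+\bP\bigl(\|T^{-1}\|>t\bigr)\le CW^2/t\,.
\end{equation*}
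\item[\textup{(ii)}] Let $A$ be deterministic and self-adjoint, with at most $W/2$ eigenvalues in $[-c_0,c_0]$. There is a random variable $\Lambda\ge1+\|T\|+\|V\|$ with $\bP(\Lambda>C)\le e^{-cW}$ and $\|\Lambda\|_p\le C_p$ such that
\begin{equation*}
|x|\le\Lambda\bigl(|Ax|+|T^*x|\bigr)\,,\qquad x\in\bC^W\,.
\end{equation*}
\end{enumerate}
\end{lemma}

\begin{proof}
The normalized trace of $V$ has density at most $CW$ and is independent of the traceless part. So each eigenvalue of $V+\Sigma$ has density at most $CW$. The norm of a row of $T^{-1}$ is the reciprocal of the distance from a column of $T$ to the span of the others. This distance is the modulus of a Gaussian variable of variance $s/W$. Union bounds now give (i).

For (ii), let $\varpi$ be the least singular value of $T^*$ on the spectral subspace of $A$ for $[-c_0,c_0]$, with $\varpi:=1$ if that subspace is trivial. Write $x=x'+x''$, with $x'$ in the subspace and $x''$ orthogonal to it. Then $c_0|x''|\le|Ax|$ and $\varpi|x'|\le|T^*x|+\|T\||x''|$. We may thus take $\Lambda:=C(1+\|T\|+\|V\|)(1+1/\varpi)$.

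The norms of $T$ and $V$ have bounded moments and exceed $C$ with probability at most $e^{-cW}$. For a fixed unit vector $x$, real if $\beta=1$, we have $\bP(|T^*x|\le t)\le(Ct)^{\beta W}$. A $t$-net of cardinality at most $(3/t)^{\beta W/2}$, with $t$ a small constant, then gives $\bP(\varpi\le c)\le e^{-cW}$. Finally, $\varpi^{-2}$ is at most $W/s$ times a sum of at most $W$ inverse chi-square variables, each with at least $W/2$ degrees of freedom. Its moments are polynomial in $W$, and the bound on $\|\Lambda\|_p$ follows.
\end{proof}

The next lemma provides the starting point of the Riccati chain.

\begin{lemma}\label{lem:start}
For $E\in\cE_\ve$, there is a real diagonal matrix $A_0$ with $|\xi(A_0)|\le C/g$ and $\|A_0^{\pm1}\|\le W^5$.
\end{lemma}

\begin{proof}
Let $\cS$ be the class of functions $f(\zeta)=\int(x-s\zeta)^{-1}\nu(dx)$ on $\bC_+$, where $\nu$ is a positive measure of mass at most one. Equivalently, $f$ is analytic, $\im f\ge0$, and $|f(\zeta)|\le1/(s\im\zeta)$. If $f\in\cS$ fixes $m$, then $|f'(m)|\le1$ by the Schwarz--Pick lemma. For such an $f$, define
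\begin{equation*}
\omega_0:=f\,,\qquad\omega_{k+1}(\zeta):=-\bigl(E+s\zeta+s_0\omega_k(\zeta)+sf(\omega_k(\zeta))\bigr)^{-1}\,.
\end{equation*}
Each $\omega_k$ belongs to $\cS$ and fixes $m$. At $\zeta=\omega_k=m$, the derivative of the right-hand side in $\omega_k$ has modulus at most $s_0+s<1$. Hence $\omega_k$ converges near $m$. By Vitali's theorem, it converges on $\bC_+$ to some $\hat f\in\cS$. The limit fixes $m$ and satisfies $(\phi-f)(\hat f(\zeta))=\zeta$. Differentiating gives
\begin{equation*}
\hat f'(m)=\frac1{\mu+\mu^{-1}-f'(m)}\,,\qquad\hat f''(m)=\hat f'(m)^3\bigl(f''(m)-\phi''(m)\bigr)\,.
\end{equation*}
Now iterate $f\mapsto\hat f$, starting from $-1/(E+\zeta)$. The first formula is a M\"obius map with attracting fixed point $\mu$, and its repelling fixed point $1/\mu$ lies outside the closed unit disc. So the first derivatives converge to $\mu$, and then the second derivatives converge to $m_2$. After finitely many steps, we obtain $f\in\cS$ with $\rho^{k-3/2}|f^{(k)}(m)-m_k|\le1/g$ for $k=0,1,2$.

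Complete the measure of this $f$ to a probability measure by an atom at $+\infty$, and replace it by the empirical measure of its $(i-\frac12)/W$ quantiles, $1\le i\le W$. The distribution function changes by at most $1/W$. The total variation of $x\mapsto(x-sm)^{-k-1}$ is at most $C\rho^{-k-1}$, so $\rho^{k-3/2}f^{(k)}(m)$ changes by at most $C/g$. Moving each atom to a nearest point of $\{W^{-5}\le|x|\le W^5\}$ causes a smaller error. We take the resulting atoms as the diagonal entries of $A_0$.
\end{proof}

The last lemma is used in the proof of Lemma~\ref{lem:additive}.

\begin{lemma}\label{lem:smallball}
Let $\Sigma$ be deterministic and self-adjoint, and let $x,y$ be deterministic unit vectors, real if $\beta=1$. Then
\begin{equation*}
\bE\log|\langle x,(V+\Sigma)^{-1}y\rangle|\ge-C\log(W+\|\Sigma\|)\,.
\end{equation*}
\end{lemma}

\begin{proof}
By invariance, we may assume that $y$ is the first basis vector. Write $x=(x_1,x')$ and $V+\Sigma=\left(\begin{smallmatrix}q&b^*\\b&B\end{smallmatrix}\right)$. Then
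\begin{equation*}
\langle x,(V+\Sigma)^{-1}y\rangle=\frac Z{q-b^*B^{-1}b}\,,\qquad Z:=\bar x_1-\langle B^{-1}x',b\rangle\,.
\end{equation*}
The proof of Lemma~\ref{lem:Gauss}\,(i) applies to $B$, so $\bE\log^+|q-b^*B^{-1}b|\le C\log(W+\|\Sigma\|)$. Given $B$, the variable $Z$ is Gaussian, with mean $z=\bar x_1-\langle B^{-1}x',\bE b\rangle$ and variance $s_0|B^{-1}x'|^2/W$. Moreover,
\begin{equation*}
1\le|x_1|+|x'|\le|z|+(\|\Sigma\|+\|B\|)\,|B^{-1}x'|\,.
\end{equation*}
Thus $\bE[|Z|^2\mid B]\ge cW^{-1}(1+\|\Sigma\|+\|B\|)^{-2}$. A real or circular complex Gaussian variable with any mean satisfies $\bE\log|Z|\ge\frac12\log\bE|Z|^2-C$. Averaging over $B$ completes the proof.
\end{proof}

\end{document}
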